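\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\qed{\hfill$\Box$}
\newcommand{\RL}{{\mathbb R}}
\newcommand{\IND}{{\mathbb I}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ii}{{\rm i}}
\newcommand{\alo}{\underline{\alpha}}
\newcommand{\ahi}{\overline{\alpha}}
\newcommand{\head}[1]{\par\medskip{\sc #1}}

\title{The Storage Capacity of Two-Layer Threshold Networks\\
Via Minimal-Mass Covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\bf Abstract}
{\small
\begin{quote}
Suppose a network with one hidden layer of $K$ threshold units is asked
to reproduce random binary labels attached to Gaussian patterns in
$\RL^d$. A classical counting argument shows that it can store at most
about $\log_2K$ labels per weight. For committee machines, replica
calculations from the 1990s predict a capacity of order
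$\sqrt{\log K}$. We prove that, as $d\to\infty$ and then $K\to\infty$,
the capacity is $(\frac12+o(1))\log_2K$, both for the fully connected
committee machine and for networks with arbitrary output weights and
thresholds. We also show that the capacity of the tree committee
machine is bounded in $K$. The predicted growth rate is therefore wrong
for both machines, in opposite directions. The main proofs treat the
network as a codebook. The direct part uses a random codebook from
which heavy codewords are excluded, and the converse covers all
networks by minimizing mutual information plus the logarithm of a mass.

\medskip
{\bf Index Terms} -- Storage capacity, committee machine, sphere
covering, measure concentration, noise stability.
\end{quote}
}

\section{Introduction}

Suppose $X_1,\ldots,X_n$ are independent standard Gaussian vectors (or
``patterns'') in $\RL^d$, and $Y_1,\ldots,Y_n$ are independent fair
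signs (or ``labels''), independent of the patterns. A {\em network}
with $K$ hidden units is a function
\begin{equation}
f(x)=\sgn\Big(\sum_{j=1}^Kc_j\,\sgn(w_j\cdot x-b_j)-b_0\Big),
\label{eq:net}
\end{equation}
where $w_j\in\RL^d\setminus\{0\}$, the $b_j$ and $c_j$ are real, and
$\sgn t$ equals $1$ for $t>0$ and $-1$ otherwise. It {\em stores} the
data if $f(X_i)=Y_i$ for all $i$. The hidden layer has $Kd$ weights, so
we take $n=\lfloor\alpha Kd\rfloor$ and ask:
$$
(*)\quad\left\{\begin{array}{l}
\mbox{\em For large $d$, how many labels per weight, $\alpha$,}\\
\mbox{\em can a network with $K$ hidden units store?}
\end{array}\right.
$$
For a given class of networks, the {\em lower capacity} $\alo(K)$ is
the supremum of those $\alpha$ for which some member of the class
stores the data with probability tending to one as $d\to\infty$. The
{\em upper capacity} $\ahi(K)$ is the infimum of those $\alpha$ for
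which this probability tends to zero. For a single unit both equal~2
\cite{cover}. We show that for the networks (\ref{eq:net}) both are
\begin{equation}
\big(\tfrac12+o(1)\big)\log_2K\qquad\mbox{as }K\to\infty.
\label{eq:answer}
\end{equation}
[Logarithms are natural unless a base is shown.]

Our approach has parallels with Kontoyiannis's work on efficient
sphere-covering \cite{kont}. There a codebook is charged for its mass
instead of its size. The best exponent is found by minimizing
$I(X;Y)+E[\log M(Y)]$, and it is attained by a random codebook whose
distribution is modified to exclude heavy codewords. We use this last idea,
though not the theorems of \cite{kont}. The labelings that networks can
produce form a codebook in $\{-1,1\}^n$. We show that the light
codewords in it almost cover the cube, and that their few errors can be
repaired. For the converse we describe a network by minimizing
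information plus log-mass, and the constant $\frac12$ comes out of the
first-order condition at the minimum.

Question $(*)$ has been studied in three forms.

\head{Example 1. (Memorization)}
Let all the parameters in (\ref{eq:net}) be free. Baum \cite{baum}
showed that about $n/d$ units store any labeling of $n$ points in
general position, and that some configurations need this many. He used
pairs of parallel units, each pair isolating $d$ points in a thin slab.
This gives a constant number of labels per weight. Counting the
labelings that networks can produce gives
$\ahi(K)\leq(1+o(1))\log_2K$; see Baum \cite{baum} and Mitchison and
Durbin \cite{md}. Sakurai \cite{sakurai} showed that specially designed
sets of order $Kd\log K$ points can be shattered. For random patterns
we know of no earlier proof that the capacity is unbounded. By
(\ref{eq:answer}), the counting bound is too large by exactly a factor
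of two.

\head{Example 2. (The Fully Connected Committee Machine)}
Take $K$ odd, all $c_j=1$ and all $b_j=0$, so that the output is a
majority vote. This is a basic model in the statistical mechanics of
learning \cite{bhs,engel,evdb}. Using the replica method, Urbanczik
\cite{urb} and Xiong, Kwon and Oh \cite{xko} obtained the capacity
$\frac{16}{\pi-2}\sqrt{\log K}$ for large $K$. Corollary~1 shows that
the capacity is given by (\ref{eq:answer}), which grows faster.

\head{Example 3. (The Tree Committee Machine)}
Here the output is again a majority vote, but the patterns lie in
$\RL^{Kd}$ and each unit reads its own block of $d$ coordinates. There
are still $Kd$ weights. Monasson and Zecchina \cite{mz} predicted the
capacity $\frac{16}{\pi}\sqrt{\log K}$. This divergence has since been
contrasted with the finite capacities predicted for continuous
activation functions \cite{bmz,zp}. Rigorous upper bounds for given $K$
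appear in \cite{md,stojnic}. Theorem~1 shows that there is no
divergence.

\medskip
Section~2 states the two results on committee machines and proves
Theorem~1. The direct result, Theorem~2, is proved in Section~3.
Section~4 turns to arbitrary networks and deduces the converse,
Theorem~3, from a covering result, Theorem~4. That result is proved in
Section~5, with some Gaussian estimates left to the Appendix.

\section{Committee Machines}

We say that an event holds {\em with high probability} if its
probability tends to one as $d\to\infty$ with $K$ fixed. Constants in
$O(\cdot)$ are absolute unless a subscript says otherwise, and
$\|\cdot\|$ is the operator norm. An {\em $r$-frame} is a matrix with
$r$ orthonormal rows. Write $P^n$ for the uniform distribution on
$\{-1,1\}^n$, and $[C]_D$ for the set of strings that differ from some
element of $C$ in at most $Dn$ places.

\head{Theorem 1.} {\em There is an absolute constant $c$ such that tree
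committee machines have $\ahi(K)\leq c$ for every odd $K$.}

\head{Theorem 2.} {\em As $K\to\infty$ through odd values, fully
connected committee machines have}
$$\alo(K)\geq\tfrac12\log_2K-O(\log\log K).$$

\head{Remark 1.} Theorem~1 needs only standard tools, although we have
not seen it noted before. We do not find the best $c$. Theorem~2 is an
existence result and gives no efficient way to find the weights.

\medskip
The construction behind Theorem~2 is as follows. As in \cite{baum}, we
pair the units into $L\approx K/2$ slabs, and output $+1$ on their
union. Our slabs are thicker than Baum's: each holds about $d\log K$
patterns, and their union has probability about $\frac12$. A slab has
width of order $1/K$, so turning it through a slightly larger angle
replaces most of its contents. There are therefore about $K^d$
essentially different choices for each slab, and $K^{Ld}$ for the
machine. We show that when $2^n$ is somewhat smaller than $K^{Ld}$,
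these choices produce nearly $2^n$ labelings on the exponential scale.
By measure concentration one of them is close to $(Y_1,\ldots,Y_n)$,
and a few spare units remove the errors.

The last step needs care. All votes have equal weight, so an error at a
pattern lying in very many slabs cannot be repaired cheaply. Since
$n\to\infty$ with $K$ fixed, uniformly random slabs always produce such
patterns. This is the heavy-codeword difficulty of \cite{kont}, and we
also resolve it by changing the distribution of the codewords.

The following known results will be used.

\head{Lemma 1.} {\em
$(i)$ {\rm\cite[Proposition~2.1.1]{talagrand}} For nonempty
$C\subset\{-1,1\}^n$ and $D\geq0$,
$$P^n([C]_D)\geq1-e^{-nD^2/2}/P^n(C).$$

$(ii)$ {\rm\cite{ss}} Let $\Pi$ be an $L\times L$ orthogonal projection
of rank $\ell$, and let $0<\eta<1$. There is a set $J$ of at least
$\lfloor(1-\eta)^2\ell\rfloor$ indices whose principal submatrix
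satisfies $\Pi_{JJ}\succeq(\eta^2\ell/L)I$.

$(iii)$ {\rm\cite[Chapter~13]{blm}} There is an absolute constant $c_*$
such that, for any $x_1,\ldots,x_n\in\RL^d$ and independent fair signs
$\varepsilon_i$,
$$E\sup_w\sum_i\varepsilon_i\sgn(w\cdot x_i)\leq c_*\sqrt{nd}.$$

$(iv)$ {\rm\cite{cover}} One unit produces at most $(em/(d+1))^{d+1}$
labelings of $m>d$ given points in $\RL^d$. Hence the networks
(\ref{eq:net}) produce at most $2^{2^K}(em/(d+1))^{K(d+1)}$.

$(v)$ {\rm\cite[Chapter~7]{eaton}} Let $U$ be a fixed and $\tilde U$ a
uniformly random $K$-frame in $\RL^d$, where $d>2K$. Then
$Q=\tilde UU^T$ has density proportional to
$\det(I-QQ^T)^{(d-2K-1)/2}$ on $\{\|Q\|<1\}$.}

\medskip
{\em Proof of Theorem~1}: Write $x^{(j)}$ for the $j$th block of $x$,
and let
$$Z_w(x)=K^{-1/2}\sum_{j=1}^K\sgn(w_j\cdot x^{(j)}),\qquad
\psi(t)=\max\{-t,0\}.$$
For fixed $w$ the $K$ votes on $X_1$ are independent fair signs. So
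$EZ_w^2=1$ and $EZ_w^4\leq3$, and H\"older's inequality gives
$E\psi(Y_1Z_w(X_1))=\frac12E|Z_w|\geq1/(2\sqrt3)$. A machine that
stores the data has $\psi(Y_iZ_w(X_i))=0$ for all $i$. If one exists,
then
$$\Delta=\sup_w\Big[E\psi(Y_1Z_w(X_1))
-\frac1n\sum_{i=1}^n\psi(Y_iZ_w(X_i))\Big]\geq\frac1{2\sqrt3}.$$
On the other hand, $\psi$ is 1-Lipschitz, so symmetrization and the
contraction principle \cite[Chapter~11]{blm} give
$$E\Delta\leq\frac2nE\sup_w\sum_i\varepsilon_iZ_w(X_i)
=\frac2{n\sqrt K}\sum_{j=1}^KE\sup_{w_j}\sum_i
\varepsilon_i\sgn(w_j\cdot X_i^{(j)})\leq2c_*\sqrt{\frac{Kd}n},$$
where the last step is Lemma~1~$(iii)$. For $\alpha=64c_*^2$ the right
side tends to $1/4<1/(2\sqrt3)$. Changing one pair $(X_i,Y_i)$ changes
$\Delta$ by at most $\sqrt K/n$, so $\Var\Delta\leq K/n\to0$ by the
Efron--Stein inequality. Hence, with high probability, no machine
stores the data. \qed

\section{Proof of Theorem 2}

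Fix a large odd $K$. Let $L$ be the largest even integer not exceeding
$(1-1/\log K)K/2$, and put
$$\eta=(\log K)^{-9},\qquad D=(\log K)^{-4},\qquad
k=\lceil10\log K\rceil,\qquad\sigma=\eta^{-9}/L.$$
It suffices to show that, with high probability, we can store
\begin{equation}
n=\lfloor(1-\eta)Ld\log_2(1/\sigma)\rfloor
\label{eq:n}
\end{equation}
labels. Our machine will have no {\em ties}, meaning that
$w_j\cdot X_i\neq0$ for all $i,j$. It therefore gives opposite outputs
at $X_i$ and $-X_i$. Replacing $(X_i,Y_i)$ by $(-X_i,-Y_i)$ where
necessary, we may assume that $X_i=(R_i,X_i')$, where $R_i$ is the
absolute value of a standard normal, $X_i'$ is standard Gaussian in
$\RL^{d-1}$, and all the $R_i,X_i',Y_i$ are independent.

\medskip
{\em The slabs.} Cut $(-\pi/2,\pi/2)$ into $L$ equal arcs. Take the
middle part of the $j$th arc, of relative length $\log2$, and let
$I_j=(a_j,b_j)$ be its image under the tangent function. These
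intervals are bounded and disjoint, and since $L$ is even their
closures avoid~0. For $r>0$ and a standard normal $Z$ with density
$\phi$, let $p_j(r)=\Pr\{Z\in rI_j\}$, so that $\sum_jp_j(r)\leq1$. As
$\arctan(Z/R_1)$ is uniform,
\begin{equation}
Ep_j(R_1)=(\log2)/L.
\label{eq:pmean}
\end{equation}
Call $r$ {\em regular} if $\eta\leq r\leq1/\eta$; this fails for $R_1$
with probability at most $2\eta$. The density of $\arctan(Z/r)$ at
$\omega$ is $(r+z^2/r)\phi(z)$, where $z=r\tan\omega$. Its supremum and
total variation are $O(r+1/r)$. Since $1/(\eta L)\leq\eta$, for regular
$r$ we get $\max_jp_j(r)=O(\eta)$ and
\begin{equation}
\sum_jp_j(r)=\log2+O(\eta),\qquad
\prod_j(1-p_j(r))=\tfrac12+O(\eta).
\label{eq:half}
\end{equation}

Let $U$ be an $L$-frame in $\RL^{d-1}$ with rows $u_j$. We say that
$x=(r,x')$, $r>0$, lies in the $j$th slab if $u_j\cdot x'\in rI_j$. Let
$m_U(x)$ be the number of slabs containing $x$, and let
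$f_U=\sgn(2m_U-1)$. In the absence of ties,
\begin{equation}
2m_U(x)-1=\sgn(-r)+\sum_{j=1}^L
\big[\sgn(u_j\cdot x'-a_jr)+\sgn(b_jr-u_j\cdot x')\big],
\label{eq:votes}
\end{equation}
so $f_U$ is a committee machine with $2L+1$ units. The next lemma,
proved at the end of this section, bounds how often two such machines
agree.

\head{Lemma 2.} {\em Let $U,\tilde U$ be $L$-frames, $Q=\tilde UU^T$
and $\Sigma=I-QQ^T$. Let $t$ be the number of eigenvalues of $\Sigma$
below $\sigma^2$. There is a set $J\subset\{1,\ldots,L\}$ with
$|J^c|\leq t+3\eta L$ such that, for every regular $r$,}
$$2\Pr\{f_U(r,X_1')=f_{\tilde U}(r,X_1')\}
\leq\exp\Big\{\sum_{j\notin J}p_j(r)+O(\eta)\Big\}.$$

{\em The codebook.} Given the patterns, draw $u_1,\ldots,u_L$ in turn.
Let $H_j$ be the set of $i$ such that $X_i$ lies in $k$ of the first
$j-1$ slabs. If $|H_j|>K^{-4}d$, abort. Otherwise, choose $u_j$
uniformly among the unit vectors orthogonal to $u_1,\ldots,u_{j-1}$ and
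to all $X_i'$ with $i\in H_j$. Since $0\notin I_j$, a pattern in $H_j$
enters no further slab. Thus $m_U(X_i)\leq k$ for all $i$, and almost
surely there are no ties.

The procedure aborts with probability tending to zero. Indeed, when
$u_j$ is chosen, the components of the $X_i'$, $i\notin H_j$,
orthogonal to $u_1,\ldots,u_{j-1}$ have not been examined. So the
projections $u_j\cdot X_i'$, $i\notin H_j$, are independent standard
normals given the past. Hence the number of patterns that ever lie in
$k$ slabs is stochastically dominated by a binomial variable with $n$
trials and success probability at most
$$2^{-k}E\prod_j(1+p_j(R_1))\leq e2^{-k}\leq K^{-6}.$$
The claim follows because $K^{-6}n\leq\frac12K^{-4}d$.

Let $\nu(y)$ be the probability, given the patterns, that the procedure
does not abort and $(f_U(X_1),\ldots,f_U(X_n))=y$. Our codebook is
$C_n=\{y:\nu(y)>0\}$. We have just seen that $\nu(C_n)\geq\frac12$ with
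high probability.

\medskip
{\em The size of the codebook.} We show that, with high probability,
\begin{equation}
2^n\sum_y\nu(y)^2\leq e^{O(\eta n)}.
\label{eq:second}
\end{equation}
By (\ref{eq:pmean}) and the law of large numbers, we may condition on
values $R_1,\ldots,R_n$ of which at most $3\eta n$ are irregular, and
which satisfy $\sum_ip_j(R_i)\leq(1+\eta)n(\log2)/L$ for every $j$.

Consider a fixed chain ${\cal H}=(H_1\subset\cdots\subset H_L)$ with
$|H_L|\leq h=K^{-4}d$. There are at most $(enL/h)^h\leq e^{\eta n}$
such chains. Let $\nu_{\cal H}$ be the law of the labeling obtained
when the frame is drawn using these prescribed sets. Then
$\nu\leq\sum_{\cal H}\nu_{\cal H}$, so it suffices to bound
$$2^nE\sum_y\nu_{\cal H}(y)\nu_{\tilde{\cal H}}(y)
=2^n\Pr\{f_U(X_i)=f_{\tilde U}(X_i)\mbox{ for all }i\}.$$
Here $U$ and $\tilde U$ are drawn independently, given the patterns,
using the chains ${\cal H}$ and $\tilde{\cal H}$. They are independent
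of all $X_i'$ with $i\notin H_L\cup\tilde H_L$. Condition on both
frames, ignore the $O(\eta n)$ indices that lie in $H_L\cup\tilde H_L$
or have $R_i$ irregular, and apply Lemma~2 to the rest. This bounds the
last display by
\begin{equation}
e^{O(\eta n)}E\big[2^{nt/L}\big]
\leq e^{O(\eta n)}E\big[(\det\Sigma)^{-(1-\eta)d/2}\big],
\label{eq:det}
\end{equation}
where we used (\ref{eq:n}) and $\det\Sigma\leq\sigma^{2t}$.

Now $\det\Sigma=\prod_j\delta_j^2$, where $\delta_j$ is the distance
from $\tilde u_j$ to the span $V$ of
$u_1,\ldots,u_L,\tilde u_1,\ldots,\tilde u_{j-1}$. Given the patterns
and these vectors, $\tilde u_j$ is uniform on the unit sphere of a
subspace $W$ of dimension $m\geq d-1-L-h$, and
$\dim(W\cap V^\perp)\geq m-2L$. So $\delta_j^2$ stochastically
dominates a Beta$(a,L)$ variable with $a=m/2-L$. For large $d$ we have
$a-(1-\eta)d/2\geq1$. In terms of the beta function, the conditional
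mean of $\delta_j^{-(1-\eta)d}$ is then at most
${\rm B}(1,L)/{\rm B}(a,L)\leq d^L$. Hence the last expectation in
(\ref{eq:det}) is at most $d^{L^2}=e^{o(n)}$. Summing over pairs of
chains and applying Markov's inequality proves (\ref{eq:second}).

By Cauchy--Schwarz, $\frac14\leq|C_n|\sum_y\nu(y)^2$, and so
$P^n(C_n)\geq e^{-O(\eta n)}$. Since $D^2=\eta\log K$ and $K$ is large,
Lemma~1~$(i)$ gives $P^n([C_n]_D)\to1$. Thus, with high probability,
there is a frame $U$ without ties such that $m_U(X_i)\leq k$ for all
$i$, and $f_U(X_i)\neq Y_i$ for at most $Dn$ indices.

\medskip
{\em Repairing the errors.} Almost surely any $d$ patterns are linearly
independent. So for any set $G$ of at most $d-1$ indices, there is a
vector $v$ with $v\cdot X_i=0$ exactly when $i\in G$. For small
$\delta>0$,
$$\sgn(\delta R_i+v\cdot X_i)+\sgn(\delta R_i-v\cdot X_i)
=2\,\IND_{\{i\in G\}}\qquad\mbox{for all }i.$$
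Negating both weight vectors gives $-2\,\IND_{\{i\in G\}}$ instead. We
add 2 to the vote (\ref{eq:votes}) at the errors with $Y_i=1$. For each
$l=1,\ldots,k$, we subtract 2 at the errors with $Y_i=-1$ and
$m_U(X_i)\geq l$. The vote at every $X_i$ then has the sign of $Y_i$.
The number of extra units used is at most
$$2(k+1)\Big(\frac{Dn}{d-1}+1\Big)=O\big(K/(\log K)^2\big),$$
which is less than $K-2L-1$. An even number of units remain, and we put
them in canceling pairs $\sgn(r)+\sgn(-r)$. This proves the theorem.
\qed

\medskip
{\em Proof of Lemma~2}: Let $\ell=L-t$ and $s=\eta^{-7}/L$. If
$\ell<\eta L$, take $J$ to be empty. Otherwise
$\Sigma\succeq\sigma^2\Pi$ for a projection $\Pi$ of rank $\ell$, and
Lemma~1~$(ii)$ gives a set $J$ with $|J|\geq\ell-3\eta L$ and
$\Sigma_{JJ}\succeq\sigma^2\eta^3I\succeq s^2I$.

Put $z=UX_1'$ and $\tilde z=\tilde UX_1'$. The conditional covariance
of $\tilde z$ given $z$ is $\Sigma$. We may therefore write
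$\tilde z_J=\mu+s\xi$, with $\xi$ standard Gaussian and independent of
the Gaussian pair $(z,\mu)$. Since $\tilde z$ is itself standard, $\mu$
has covariance $(1-s^2)I$. Hence the variables
$\pi_j=\Pr\{\tilde z_j\in rI_j\,|\,\mu_j\}$, $j\in J$, are independent.
They satisfy $E\pi_j=p_j(r)$ and $\pi_j\leq r|I_j|/s$.

If $rI_j$ meets $[-1/\eta,1/\eta]$, then the derivative of the tangent
is $O(\eta^{-4})$ on the $j$th arc. In that case
$r|I_j|=O(\eta^{-5}/L)$ and $\pi_j=O(\eta^2)$. The remaining intervals
$rI_j$ have total Gaussian measure at most $\eta^2$. So the product
$\Theta=\prod_{j\in J}(1-\pi_j)$ of independent factors in $[0,1]$ has
$$\Var\Theta\leq\sum_{j\in J}E\pi_j^2=O(\eta^2).$$
Let $q=\prod_j(1-p_j(r))$, which is the probability of $\{m_U=0\}$ and
also of $\{m_{\tilde U}=0\}$. Then
$$\Pr\{m_U=m_{\tilde U}=0\}\leq E[\IND_{\{m_U=0\}}\Theta]
\leq qE\Theta+O(\eta).$$
By (\ref{eq:half}),
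$$\Pr\{f_U=f_{\tilde U}\}=1-2q+2\Pr\{m_U=m_{\tilde U}=0\}
\leq E\Theta+O(\eta).$$
Finally,
$2E\Theta\leq2\exp\{-\sum_{j\in J}p_j(r)\}
=\exp\{\sum_{j\notin J}p_j(r)+O(\eta)\}$. \qed

\medskip
Improving an exponentially weak second-moment bound by concentration is
a device of Frieze \cite{frieze}. Second moments were used for single
slab-shaped units, with binary weights, by Aubin, Perkins and
Zdeborov\'a \cite{apz}.

\section{The General Case}

We now allow arbitrary output weights and thresholds in (\ref{eq:net}).
The distortion between two networks is
$\rho(f,g)=\Pr\{f(X)\neq g(X)\}$, where $X$ is standard Gaussian.

\head{Theorem 3.} {\em The class of all networks (\ref{eq:net}) has
$\ahi(K)\leq(\frac12+o(1))\log_2K$.}

\head{Theorem 4.} {\em Let $\theta>\frac12$ and $\epsilon>0$. For
$K\geq K_0(\theta,\epsilon)$ and $d\geq d_0(K,\theta,\epsilon)$, the
networks (\ref{eq:net}) can be covered by at most $K^{\theta Kd}$ balls
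of $\rho$-radius $\epsilon$, centered at networks of the same form.}

\medskip
Theorems~2 and~3 together answer question $(*)$. (For even $K$, apply
Theorem~2 to $K-1$ and give the last unit output weight zero.)

\head{Corollary 1. (Storage Capacity)} {\em For the class of all
networks, and also for fully connected committee machines,}
$$\lim_{K\to\infty}\frac{\alo(K)}{\log_2K}
=\lim_{K\to\infty}\frac{\ahi(K)}{\log_2K}=\frac12.$$

Adding units can only help, so we may solve for $K$.

\head{Corollary 2. (Memorization)} {\em Let $\epsilon>0$, let $A$ be
sufficiently large, and take $n=\lfloor Ad\rfloor$. With probability
tending to one as $d\to\infty$, the least number of hidden units needed
to store the data lies between $(2-\epsilon)A/\log_2A$ and
$(2+\epsilon)A/\log_2A$.}

\head{Remark 2.} These results concern Gaussian patterns, with
$d\to\infty$ before $K\to\infty$. We do not prove that
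$\alo(K)=\ahi(K)$ for a fixed $K$.

\medskip
The idea of Theorem~4 is that a unit needs to be described accurately
only if another unit nearly cancels it. Describing every unit to
accuracy $1/K$ would cost $K\log K$ nats per dimension. Instead we
assign each unit a mass that measures its remaining uncertainty, and we
buy information only while it reduces the log-mass by more than it
costs. The mass is calibrated so that a direction is worth describing
when it serves about two units at once. When no such direction is left,
about $\frac12K\log K$ nats at most have been spent. The undetermined
units are then too weakly correlated to cancel, and their weighted
majority is stable under noise.

\medskip
{\em Proof of Theorem~3}: Fix $\gamma>\frac12$ and let
$n=\lfloor\gamma Kd\log_2K\rfloor$. Choose $\theta\in(\frac12,\gamma)$
and $D\in(0,\frac12)$ with $\theta/\gamma+h_2(D)<1$, where $h_2$ is the
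binary entropy in bits. Choose an integer $T$ with
$(3/T)^D\leq2^{-7}$, and let $K$ be large.

Let ${\cal E}$ be the event that some two networks with
$\rho(f,g)\leq1/T$ disagree on at least $Dn$ of the patterns. We bound
its probability using a second sample, as in \cite{vc}. Draw $Tn$
further patterns. On ${\cal E}$, by Markov's inequality, the offending
pair disagrees on at most $2n$ of these with conditional probability at
least $\frac12$. Its disagreement set in the whole sample then has at
most $3n$ elements, at least $Dn$ of which are among the first $n$.

Condition on the unordered sample. By Lemma~1~$(iv)$, for large $K$ and
$d$ there are at most $2^{5n}$ disagreement sets, because
$2/\gamma<5$. Under a random ordering, a set of at most $3n$ elements
occupies $\lceil Dn\rceil$ prescribed positions with probability at
most $(3/T)^{Dn}$. Therefore
$$\Pr({\cal E})\leq2\cdot2^{5n}\cdot2^n(3/T)^{Dn}\leq2^{1-n}.$$

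Apply Theorem~4 with $\epsilon=1/T$, and let $C_n$ be the set of
labelings produced by the centers. Outside ${\cal E}$, every labeling
that can be stored lies in $[C_n]_D$. But
$$P^n([C_n]_D)\leq K^{\theta Kd}\,2^{nh_2(D)-n}
\leq2^{n(\theta/\gamma+h_2(D)-1)+1}\to0,$$
and the labels are independent of $C_n$. \qed

\section{Proof of Theorem 4}

There are three steps. The first two concern weakly correlated units:
we bound the characteristic function of their weighted vote, and deduce
that its sign is stable under noise. For independent units this is the
familiar stability of weighted majority; compare Peres \cite{peres}.
The third step reduces every network to this case.

Fix $\kappa\in(0,1)$. Call a centered Gaussian vector $u$
{\em weakly correlated} if its covariance is $I+B$, where $B$ has zero
diagonal and $B\preceq\kappa I$. The covariance may be singular. The
following lemma is proved in the Appendix.

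\head{Lemma 3.} {\em Let $u,u'$ be jointly Gaussian and centered, each
with covariance $\Gamma$, where $\Gamma_{jj}=1$. Let their
cross-covariance be $(1-\tau^2)\Gamma$, with $0\leq\tau\leq1$.

$(i)$ If $G(u)=\sum_jg_j(u_j)$, with square-integrable terms, then
\begin{align*}
\Var G(u)&\leq\|\Gamma\|\sum_j\Var g_j(u_j),\\
E(G(u)-G(u'))^2&\leq\|\Gamma\|\sum_jE(g_j(u_j)-g_j(u_j'))^2.
\end{align*}

$(ii)$ For every $a$,
$\Pr\{\IND_{\{u_j>a\}}\neq\IND_{\{u_j'>a\}}\}\leq\tau e^{-a^2/2}$.

$(iii)$ Suppose $u$ is weakly correlated. Let $h=(h_j(u_j))_j$, where
each $h_j$ is bounded and vanishes outside an interval of length
$s\leq1$. Then}
$$E|h\cdot Bh|=O_\kappa(s^{1/4})\,E|h|^2.$$

\subsection{Step 1}

Let $u$ be weakly correlated. Let $R\geq1$, $|a_j|\leq R$ and
$t_j\in[-\pi,\pi]$, and put
$$\lambda_j=e^{-a_j^2/2},\qquad\Lambda=\sum_j\lambda_jt_j^2,\qquad
T(u)=\sum_jt_j\IND_{\{u_j>a_j\}}.$$
We show that for each $\epsilon\in(0,1)$ there is an
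$A=A(\kappa,\epsilon)$ such that
\begin{equation}
\Lambda\geq AR\quad\mbox{implies}\quad|Ee^{\ii T(u)}|=O(\epsilon).
\label{eq:cf}
\end{equation}

Put $s=\epsilon^2/\Lambda$ and $\sigma=1/(\epsilon\Lambda)$. Taking
$A\geq2/\epsilon$ ensures that $s\leq\sigma\leq1/(2R)$. For
$0\leq r\leq1$, let $E_r$ denote expectation when $u$ has covariance
$I+(1-r\sigma^2)B$. Under each of these laws $u$ is weakly correlated.

Under $E_1$ we can write $u=\sqrt{1-\sigma^2}\,v+\sigma\xi$, where $v$
has covariance $I+B$ and $\xi$ is an independent standard Gaussian
vector. Given $v$, the indicators in $T$ are independent, with means
$p_j$ say. Hence, for an absolute $c>0$,
$$|E_1[e^{\ii T}|v]|
\leq\exp\Big\{-\sum_jp_j(1-p_j)(1-\cos t_j)\Big\}\leq e^{-cZ},$$
where
$$Z=\sum_jt_j^2\,\IND\{|\sqrt{1-\sigma^2}\,v_j-a_j|\leq\sigma\}.$$
Since $\sigma R\leq\frac12$, the $j$th event here has probability at
least a constant times $\sigma\lambda_j$. So $EZ$ is at least a
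constant times $\sigma\Lambda=1/\epsilon$. Also $\Var Z\leq2\pi^2EZ$ by
Lemma~3~$(i)$. Chebyshev's inequality now gives
\begin{equation}
|E_1e^{\ii T}|=O(\epsilon).
\label{eq:end}
\end{equation}

To pass from $E_1$ to $E_0$ we smooth the steps. Fix a smooth
nondecreasing function $\chi$ equal to 0 on $(-\infty,0]$ and to 1 on
$[1,\infty)$, and let $G(u)=\sum_jt_j\chi((u_j-a_j)/s)$. By
Lemma~3~$(i)$, $T-G$ has variance $O(s\Lambda)=O(\epsilon^2)$ under
every $E_r$. Therefore
\begin{equation}
|E_re^{\ii T}|=|E_re^{\ii G}|+O(\epsilon).
\label{eq:smooth}
\end{equation}
The gradient $h=\nabla G$ has $E_r|h|^2=O(\Lambda/s)$. The Gaussian
interpolation formula and Lemma~3~$(iii)$ give
$$\Big|\frac d{dr}E_re^{\ii G}\Big|
=\frac{\sigma^2}2\big|E_r[(h\cdot Bh)e^{\ii G}]\big|
=O_\kappa\big(s^{1/4}\sigma^2\Lambda/s\big)
=O_\kappa(A^{-1/4}\epsilon^{-4}).$$
For large $A$ this is at most $\epsilon$. Together with (\ref{eq:end})
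and (\ref{eq:smooth}), this proves (\ref{eq:cf}).

\subsection{Step 2}

From now on $\tau=1/\log K$. Let $u$ be weakly correlated, with at most
$K$ coordinates, and let $u'$ be as in Lemma~3. Let
$F(u)=c_0+\sum_jc_j\IND_{\{u_j>a_j\}}$, with arbitrary real $a_j$ and
$c_j$. We show that
\begin{equation}
\Pr\{\sgn F(u)\neq\sgn F(u')\}\to0\qquad\mbox{as }K\to\infty,
\label{eq:stable}
\end{equation}
uniformly over all these choices, for fixed $\kappa$.

Let $R=2\sqrt{\log K}$. Replacing the indicators with $|a_j|>R$ by
their likely values changes $F(u)$ or $F(u')$ with probability at most
$2/K$. So we may assume that $|a_j|\leq R$ and $c_j\neq0$ for all
$j\geq1$. Put $V=(\log K)^{3/4}$, so that $R/V\to0$ and $\tau V\to0$.
If $\sum_j\lambda_j\leq V$, then (\ref{eq:stable}) follows from
Lemma~3~$(ii)$ and a union bound. Otherwise, multiply $F$ by a positive
constant so that
$$\sum_j\lambda_j\min\{c_j^2,1\}=V.$$
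With probability at least $1-\tau V$, no indicator with $|c_j|>1$
differs between $u$ and $u'$. By Lemma~3~$(i)$ and~$(ii)$, the change
in the remaining part of $F$ has mean square at most $2\tau V$. So
$|F(u)-F(u')|\leq1$ with probability at least $1-3\tau V$, and it
remains to show that $\Pr\{|F(u)|\leq1\}\to0$.

We use Esseen's inequality \cite{esseen},
\begin{equation}
\Pr\{|F(u)|\leq1\}=O\Big(\int_{-1}^1|Ee^{\ii tF(u)}|\,dt\Big).
\label{eq:esseen}
\end{equation}
Let $t_j\in[-\pi,\pi]$ be congruent to $tc_j$ modulo $2\pi$. By
(\ref{eq:cf}), the integrand is $O(\epsilon)$ unless
$\sum_j\lambda_jt_j^2<AR$. Call such a $t$ bad, and let
$\omega=\sqrt{2AR/V}$, which tends to zero. Give the index $j$
probability $\lambda_j\min\{c_j^2,1\}/V$. For bad $t$, Markov's
inequality shows that
$$|t_j|<\omega\min\{|c_j|,1\}$$
on a set of indices of probability at least $\frac12$. For a fixed $j$,
the set of $t\in[-1,1]$ satisfying this inequality has length at most
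$6\omega$, as is seen by considering $|c_j|\leq1$ and $|c_j|>1$
separately. By Fubini's theorem the bad $t$ have total length at most
$12\omega$. So (\ref{eq:esseen}) is $O(\epsilon+\omega)$. As $\epsilon$
was arbitrary, (\ref{eq:stable}) follows.

\subsection{Step 3}

Let $\theta,\epsilon$ be as in the theorem. Choose $\beta$ with
$\frac12<\beta<\min\{\theta,1\}$, and put $\kappa=1/\beta-1<1$ and
$\delta=\tau/K$.

First consider a network $\varphi$ on $\RL^K$, with unit weight vectors
$v_1,\ldots,v_K$ and standard Gaussian input $\zeta$. Suppose that a
jointly Gaussian description of $\zeta$ leaves conditional covariance
$S$, where $0\prec S\preceq I$. Its mutual information with $\zeta$ is
$-\frac12\log\det S$, and the input to unit $j$ has conditional
standard deviation $s_j=|S^{1/2}v_j|$. Define
$$M(S)=\prod_{j=1}^K\max\{s_j/\delta,1\}^\beta,\qquad
\Phi(S)=-\tfrac12\log\det S+\log M(S).$$
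This is our analog of the rate function in \cite{kont}. Its
optimization is also closely related to the isotropic positions of
Barthe \cite{barthe} and Forster \cite{forster}.

The function $\Phi$ is continuous and tends to infinity as
$\det S\to0$, so it has a minimizer $S$. Since $M\geq1$,
\begin{equation}
-\tfrac12\log\det S\leq\Phi(I)=\beta K\log(1/\delta).
\label{eq:cost}
\end{equation}
Let $J=\{j:s_j>\delta\}$ and $e_j=S^{1/2}v_j/s_j$. For a unit vector
$w$, the matrices $S^{1/2}(I-tww^T)S^{1/2}$, $0\leq t<1$, are
admissible. The right derivative of $\Phi$ along this path at $t=0$ is
therefore nonnegative:
$$\frac12-\frac\beta2\sum_{j\in J}(e_j\cdot w)^2\geq0.$$
So the Gram matrix of $(e_j)_{j\in J}$ has norm at most
$1/\beta=1+\kappa$.

Now write $\zeta=m+S^{1/2}g$ and $\zeta'=m+S^{1/2}g'$. Here
$m\sim N(0,I-S)$ is independent of $(g,g')$, and $g,g'$ are standard
Gaussian with cross-covariance $(1-\tau^2)I$. For $j\notin J$, unit $j$
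takes different values at $\zeta$ and at $m$ with probability
$O(\delta)$, and likewise for $\zeta'$. So, outside an event of
probability $O(K\delta)=O(\tau)$, all these units can be replaced by
their values at $m$. Given $m$, the other units are threshold functions
of the coordinates of the weakly correlated vector
$(e_j\cdot g)_{j\in J}$. By Step~2, for large $K$ and every $\varphi$,
\begin{equation}
\Pr\{\varphi(\zeta)\neq\varphi(\zeta')\}<\epsilon/3.
\label{eq:close}
\end{equation}
The vectors $\zeta,\zeta'$ are standard Gaussian with cross-covariance
$Q=I-\tau^2S$. We have $\|Q\|<1$ and $I-QQ^T\succeq\tau^2S$, so
(\ref{eq:cost}) gives
\begin{equation}
-\tfrac12\log\det(I-QQ^T)<I^*,\qquad\mbox{where }
I^*=\beta K\log K+2K\log\log K.
\label{eq:rate}
\end{equation}
The left sides of (\ref{eq:close}) and (\ref{eq:rate}) are continuous
functions of the cross-covariance on $\{\|Q\|<1\}$. So both
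inequalities hold on a nonempty open set ${\cal O}_\varphi$ of
$K\times K$ matrices, which does not depend on $d$.

Let $d>2K$, and let $\tilde U$ be a uniformly random $K$-frame in
$\RL^d$. By Lemma~1~$(v)$ and (\ref{eq:rate}), every $K$-frame $U$
satisfies
$$\Pr\{\tilde UU^T\in{\cal O}_\varphi\}\geq c_\varphi e^{-dI^*},\qquad
c_\varphi=\frac{{\rm vol}({\cal O}_\varphi)}{{\rm vol}\{\|Q\|<1\}}.$$
On this event $\rho(\varphi\circ U,\varphi\circ\tilde U)<\epsilon/3$.
The events are therefore disjoint for networks $\varphi\circ U$ at
mutual distance at least $2\epsilon/3$. A maximal family of such
networks has at most $e^{dI^*}/c_\varphi$ members, and the balls of
radius $2\epsilon/3$ around them contain every $\varphi\circ U$.

Finally, every network on $\RL^d$ has the form $\varphi\circ U$. The
networks $\varphi$ on $\RL^K$ are totally bounded under $\rho$, because
halfspaces are, and because there are finitely many Boolean functions
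of $K$ votes. Take a finite $\epsilon/3$-net of them, independent of
$d$, and apply the above to each member. Since
$\rho(\varphi\circ U,\varphi'\circ U)=\rho(\varphi,\varphi')$, this
gives an $\epsilon$-covering of size
$O_{K,\theta,\epsilon}(e^{dI^*})$. For large $K$ we have
$I^*<\theta K\log K$, and the theorem follows. \qed

\section*{Appendix}

{\em Proof of Lemma~3}: For part $(i)$, let $\hat g(k)$ be the vector
of $k$th coefficients of the $g_j$ in the orthonormal Hermite basis.
Let $\Gamma^{(k)}$ have entries $\Gamma_{ij}^k$. The two left sides are
$$\sum_{k\geq1}\hat g(k)\cdot\Gamma^{(k)}\hat g(k)\qquad\mbox{and}
\qquad\sum_{k\geq1}2\big(1-(1-\tau^2)^k\big)\,
\hat g(k)\cdot\Gamma^{(k)}\hat g(k).$$
The entrywise product of $\|\Gamma\|I-\Gamma$ and $\Gamma^{(k-1)}$ is
positive semidefinite by Schur's theorem. Hence
$\Gamma^{(k)}\preceq\|\Gamma\|I$, which gives both bounds.

For part $(ii)$, the derivative of $\Pr\{u_j>a,\,u_j'>a\}$ with respect
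to the correlation is the joint density at $(a,a)$. So the probability
in question equals
$$\frac1\pi\int_{1-\tau^2}^1\frac{e^{-a^2/(1+r)}}{\sqrt{1-r^2}}\,dr
\leq\frac{\arccos(1-\tau^2)}\pi\,e^{-a^2/2}\leq\tau e^{-a^2/2}.$$

For part $(iii)$, note that $-I\preceq B\preceq\kappa I$. Therefore
$\|B\|\leq1$ and $\sum_jB_{ij}^2\leq1$, and the $2\times2$ principal
submatrices show that $|B_{ij}|\leq\kappa$. Let $\IND_i$ indicate that
$u_i$ lies in the interval supporting $h_i$, and put $W_i=(Bh)_i$. By
Cauchy--Schwarz it suffices to prove that
\begin{equation}
\sum_iE[\IND_iW_i^2]=O_\kappa(s^{1/2})\,E|h|^2.
\label{eq:goal}
\end{equation}
For $i\neq j$ the conditional density of $u_i$ given $u_j$ is
$O_\kappa(1)$, so
\begin{equation}
E[\IND_ih_j^2]=O_\kappa(s)\,Eh_j^2.
\label{eq:pair}
\end{equation}

We split $E[W_i^2|u_i]$ into a variance and a squared mean. Given
$u_i$, the other coordinates have covariance at most $2I$ and variances
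at least $1-\kappa^2$. Part~$(i)$ then gives
$$\Var(W_i|u_i)\leq\frac2{1-\kappa^2}\sum_jB_{ij}^2E[h_j^2|u_i].$$
By (\ref{eq:pair}), the variances contribute $O_\kappa(s)E|h|^2$ to
(\ref{eq:goal}).

For the means, let $\Delta_{ij}=\IND_i\,(E[h_j|u_i]-Eh_j)$ for
$i\neq j$. Conditioning on $u_i$ multiplies the $k$th Hermite
coefficient of $h_j$ by $B_{ij}^k$. Separating the linear term, and
using $E[\IND_iu_i^2]\leq s$, we get
$$\|\Delta_{ij}\|_2\leq(|B_{ij}|s^{1/2}+B_{ij}^2)\|h_j\|_2.$$
From (\ref{eq:pair}) we also have
$\|\Delta_{ij}\|_2=O_\kappa(s^{1/2})\|h_j\|_2$. Use the first bound
when $|B_{ij}|\leq s^{1/4}$ and the second otherwise. In both cases
$\|\Delta_{ij}\|_2=O_\kappa(s^{1/4})|B_{ij}|\,\|h_j\|_2$, and so
$$\|\IND_iE[W_i|u_i]\|_2\leq s^{1/2}|(B\,Eh)_i|
+O_\kappa(s^{1/4})\sum_jB_{ij}^2\|h_j\|_2.$$
The matrices $B$ and $(B_{ij}^2)$ both have norm at most one. Squaring
and summing over $i$ proves (\ref{eq:goal}). \qed

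\end{document}
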